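# The Langlands Reciprocity Law for Totally Real and CM Fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Class field theory identifies the $L$-function of a one-dimensional Galois representation with a Hecke $L$-function. Langlands [L1] proposed that the same happens in every dimension.

**Langlands reciprocity conjecture.** Let $K/k$ be a finite Galois extension of number fields and $\rho$ an irreducible complex representation of $\mathrm{Gal}(K/k)$ of dimension $d$. Then $L(s,\rho)=L(s,\pi)$ for a cuspidal automorphic representation $\pi$ of $GL_d(\mathbb A_k)$.

This is known for nilpotent groups [AC], for solvable groups in dimension two [L2, Tu] and three (the last case is in [W]), and for odd two-dimensional representations over $\mathbb Q$ [KW], among other special cases. Murty [Mu] deduced it for all solvable $K/\mathbb Q$ from Selberg's orthonormality conjecture. He observed that his argument would apply to any Galois extension whose Dedekind zeta function is automorphic.

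Our goal is to dispense with both Selberg's conjecture and solvability when $K$ is totally real or CM. A CM field is a totally imaginary quadratic extension $M$ of a totally real field $M^+$.

**Main theorem.** *The Langlands reciprocity conjecture holds whenever $k$ is totally real and $K$ is totally real or CM.*

There is no condition on the group or on the dimension. In particular, the zeta function of every totally real or CM field is automorphic over $\mathbb Q$, and so is every even icosahedral representation. A proof of Artin's holomorphy conjecture has been announced very recently (see [An]). We do not use it. Through the known converse theorems, holomorphy yields reciprocity only in dimension at most three.

The proof has two independent parts. In §3 we prove nonsolvable base change for a family of cohomological representations. As in the work of Dieulefait [D], the existence of a base change propagates along congruences. The hope that all forms are linked by congruences is formulated in [DP], and goes back to Mazur's connectedness theorem [Ma]. We keep residual images large by supercuspidal types, following [KW, KLS]. At the primes carrying these types, the available lifting theorems do not cover all congruences. They do show that the projector onto the forms having a base change has bounded denominators. An argument in the spirit of quantum ergodicity on graphs [AL] then shows that this projector is the identity.

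In §4 we prove a converse theorem for $GL_N$ which requires twists only by these cohomological representations of $GL_{2N-1}$. It starts from the series of Cogdell and Piatetski-Shapiro [CPS] and uses Rankin–Selberg integrals for unitary groups. The two parts together make monomial representations automorphic. In §5 we conclude by Brauer induction and Murty's orthogonality argument.

## 2. Preliminaries

We record here the results on Galois representations that we need. In §§2 and 3, $n\ge5$ is a prime.

Let $M$ be a CM field and $\Pi$ a regular algebraic, conjugate self-dual, cuspidal (RACSDC) representation of $GL_n(\mathbb A_M)$. For each prime $p$ and identification $\overline{\mathbb Q}_p\cong\mathbb C$ there is a Galois representation $r_p(\Pi)$, with semisimplified reduction $\bar r_p(\Pi)$. It satisfies local-global compatibility at all finite places, and $\Pi$ is tempered (see [BLGGT, §2.1] and [Ca]). We call such Galois representations *automorphic*.

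*Weight zero* means Hodge–Tate weights $0,\dots,n-1$. *Steinberg* means an unramified twist of the Steinberg representation. In weight zero, Steinberg components are ordinary [G]. Two local lifts of a residual representation *connect* if they lie on a common geometric component of the lifting ring, taken potentially crystalline at places above $p$ [BLGGT, §§1.3–1.4]. Fontaine–Laffaille representations and sums of crystalline characters are potentially diagonalizable. We use freely the existence of solvable extensions with prescribed completions, linearly disjoint from a given field [CHT, Lemma 4.1.2].

In the next two propositions, $r$ is the restriction to $G_M$ of an automorphic representation over a CM subfield.

**Proposition 2.1** ([BLGGT, 2.2.2, 2.4.1, 4.2.1, 4.4.1]). (a) *If $M_1/M$ is a solvable CM extension and $r|G_{M_1}$ is irreducible, then $r$ is automorphic if and only if $r|G_{M_1}$ is.*

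*Suppose now that $p>2n+2$, that $\zeta_p\notin M$, and that $\bar r_p(\Pi)|G_{M(\zeta_p)}$ is irreducible.*

(b) *Let $\bar r\cong\bar r_p(\Pi)$. If above $p$ the representations $r$ and $r_p(\Pi)$ are both potentially diagonalizable, or both Steinberg of weight zero, then $r$ is automorphic.*

(c) *Let $r_p(\Pi)$ be potentially diagonalizable above $p$. Let $S$ be a finite set of places of $M^+$, split in $M$, containing those above $p$ and those where $\bar r_p(\Pi)$ ramifies. At one place above each $v\in S$ choose a lift $\rho_v$ of $\bar r_p(\Pi)$, potentially diagonalizable with distinct weights if $v\mid p$. Then some RACSDC representation, unramified outside $S$ and congruent to $\Pi$, connects to every $\rho_v$.*

In (c), the new representation is Steinberg wherever $\rho_v$ is, and it has the inertial type of $\rho_v$ [BLGGT, 1.3.4].

A finite irreducible group $\Gamma\subset GL_n(\overline{\mathbb F}_p)$ is *adequate* if $H^1(\Gamma,\overline{\mathbb F}_p)=H^1(\Gamma,\mathfrak{pgl}_n)=0$ and its semisimple elements span the matrix algebra.

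**Proposition 2.2** (Thorne [Th, Theorem 5.1]). *Let $p$ be any prime, with $\zeta_p\notin M$ if $p$ is odd. Suppose that $\bar r\cong\bar r_p(\Pi)$, that $\bar r(G_{M(\zeta_p)})$ is adequate, and that $r$ connects to $r_p(\Pi)$ at every finite place. Then $r$ is automorphic.*

Here we have used that $n$ is odd, and that $r_p(\Pi)$ lies on a unique local component because $\Pi$ is generic.

**Lemma 2.3.** *Two lifts of the same local residual representation at $v$ connect over a finite extension in each of the following cases:*

(i) *$v\nmid p$, and both have finite inertia;*

(ii) *$v\nmid p$, and both are Steinberg;*

(iii) *$v\mid p$, and both are potentially crystalline and ordinary of weight zero;*

(iv) *$v\mid p$ is unramified, $p>n$, and both are crystalline of weight zero.*

*Proof.* In case (iv) the lifting ring is formally smooth [CHT, §2.4.1]. Otherwise, enlarge the field until the reduction and the mod $p$ cyclotomic character are trivial, and the lifts are unramified in case (i) and crystalline in case (iii). The unramified lifting ring is formally smooth.

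In cases (ii) and (iii), take both lifts upper triangular. Conjugation by $\mathrm{diag}(x^{n-1},\dots,x,1)$ with $|x|\le1$ joins each to its diagonal part. The diagonal parts differ by unramified characters with trivial reduction. So the lifts lie in a connected family.

This suffices in case (iii), where the generic fibre is regular. In case (ii) the family is open in the variety of upper triangular pairs (Frobenius, monodromy) with Steinberg diagonal. That variety is smooth: Frobenius is conjugate to its diagonal part by a unique upper unipotent matrix, and the monodromy is then an arbitrary matrix on the first superdiagonal. ∎

We say that $\Gamma$ is *large* if, up to conjugacy, it contains $SL_n(Q)$ or $SU_n(Q)$ as a normal subgroup, where $Q$ is a power of $p$ exceeding a suitable constant depending on $n$. The index is then prime to $p$.

**Proposition 2.4** ([GHT, Theorems 1.1, 1.7 and §11]). *A finite irreducible group $\Gamma$ is adequate if $p\nmid|\Gamma|$, or $p\ge2n+3$, or $\Gamma$ is large. It is also adequate if $p=n$ and it has no abelian normal subgroup of index $n$.*

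By a *$t$-group* we mean a group generated by an element $s$ of prime order $t$ with $n$ distinct eigenvalues, and an element $\phi$ normalizing $\langle s\rangle$ and permuting the eigenlines cyclically. It is irreducible.

**Lemma 2.5.** *If $t>t_0(n)$, a finite subgroup of $GL_n(\overline{\mathbb F}_p)$ containing a $t$-group is large or monomial.*

*Proof.* By Larsen and Pink [LP, Theorems 0.5–0.6], there are two possibilities for the projective image. It may lie between a finite simple group $PSL_n(Q)$ or $PSU_n(Q)$ and its normalizer; then $Q$ grows with $t$. Otherwise it lies in a proper closed subgroup $H\subset PGL_n$ with boundedly many components.

In the second case $s\in H^\circ$, and $H^\circ$ is reductive by irreducibility. Let $T$ be the maximal torus of $PGL_n$ containing $s$. Then $(H\cap T)^\circ$ is nontrivial and normalized by $\phi$. Since $n$ is prime, $\phi$ acts irreducibly on $X_*(T)\otimes\mathbb Q$, so $T\subset H$. The roots of $H^\circ$ define a $\phi$-stable partition of the $n$ eigenlines, which must consist of singletons. Hence $H$ normalizes $T$. ∎

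**Lemma 2.6.** *Fix finitely many $p$-adic fields, each with a Hodge type and an inertial type defined over a coefficient ring $\mathcal O$. There is a constant $c$ with the following property. Let $\mathcal R$ be the completed tensor product of the corresponding potentially crystalline lifting rings of any residual representations, over any unramified extension of $\mathcal O$. Then $p^ce\in\mathcal R$ for every idempotent $e\in\mathcal R[1/p]$.*

*Proof.* These rings are versal rings of a single flat $p$-adic formal algebraic stack of finite type [EG, 4.8.10, 4.8.12]. Their generic fibres are formally smooth [Ki, 3.3.8]. Take a smooth affine cover $\mathrm{Spf}\,A$ of the stack. The ring $A$ is excellent and $A[1/p]$ is regular, so its normalization satisfies $p^c\widetilde A\subset A$ for some $c$.

This inclusion persists under unramified extension, completion, and adjunction of formal variables. After these operations, $A$ becomes a power series ring over an unramified extension of $\mathcal R$. Idempotents lie in the normalization. ∎

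Finally, suppose that $M/M^+$ is unramified at all finite places, and let $R$ be a nonempty finite set of split places. There is a definite unitary group $G_R$ over $M^+$, attached to a division algebra, which is the unit group of a local division algebra at each place of $R$ and is quasi-split at the other finite places. We use the following facts (see [CHT, §3.3] and [HT, §VI.2]).

Consider automorphic representations of $G_R$ that are trivial at infinity, spherical at inert places, and correspond to a supercuspidal representation at some place of $R$. Their base changes are exactly the RACSDC representations of weight zero that are unramified at inert places, square integrable at $R$, and supercuspidal at some place of $R$. The correspondence is compatible with the local ones.

## 3. Base change

Let $n>23$ be a prime not of the form $(a^d-1)/(a-1)$ with $a$ a prime power. There are infinitely many such primes, since only $O(\sqrt x\log x)$ primes up to $x$ are excluded. A transitive group of degree $n$ is then $A_n$, $S_n$, or a subgroup of the affine group of $\mathbb F_n$, by Burnside's theorem and [Gu].

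Put $m=n!$. Let $L/k$ be a Galois extension of totally real fields with $L\supset\mathbb Q(\zeta_m)^+$. Let $E$ be an imaginary quadratic field that is split at $n$ and ramified at two primes unramified in $L$, and put $F=kE$. The ramification condition ensures that $\zeta_p\notin FL$ for every odd prime $p$.

Suppose that $t>\max(t_0(n),n^2)$ and $q$ are primes and that $q$ has order $n$ modulo $t$. Let $\theta$ be a character of $\mathbb F_{q^n}^\times$ of order $t$. A representation of $GL_n(\mathbb Q_q)$ has *type $\theta$* if inertia acts on its parameter by $\bigoplus_i\theta^{q^i}$. It is then supercuspidal, and modulo any $p\ne q,t$ the local Galois image is a $t$-group.

Fix such a triple $(t_1,q_1,\theta_1)$ with $q_1>n^2$ split completely in $FL$. Fix a place $\tilde v$ of $F$ above each place $v\mid q_1$ of $k$.

**Theorem 3.1.** *Let $\Pi$ be a RACSDC representation of $GL_n(\mathbb A_F)$ of type $\theta_1$ at each $\tilde v\mid q_1$. Suppose that its parameter at some place above $n$ is an irreducible primitive representation of the Weil group. Then $r_p(\Pi)|G_{FL}$ is automorphic.*

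We shall pass from $F$ to fields $M$ obtained by adjoining totally real solvable extensions of $\mathbb Q$ in which $q_1$ splits. Write $M'=ML$. We take these extensions linearly disjoint from the normal closure of $FL(\zeta_{q_1-1})$, so that $\zeta_p\notin M'$ for odd $p$.

Call a RACSDC representation $\pi$ over $M$ *good* if $r_p(\pi)|G_{M'}$ is automorphic. This is a condition on Satake parameters. It does not depend on $p$, and it is invariant under $\mathrm{Aut}(\mathbb C)$ by [Cl]. By Proposition 2.1(a), it is unaffected by the changes of field just described.

We first reduce to weight zero. Take a large prime $\ell_1\not\equiv1\pmod n$ that splits in $E$. By Clifford's theorem, $\bar r_{\ell_1}(\Pi)$ remains irreducible over $M'(\zeta_{\ell_1})$ for all our fields $M$. Choose such a field $F_1$, split over $F$ above $n$, so that $\bar r_{\ell_1}(\Pi)$ and the mod $\ell_1$ cyclotomic character become trivial above $\ell_1$, and the ramified places of $\Pi$ become split over $F_1^+$. Proposition 2.1(c) gives $\Pi_1$ over $F_1$, of weight zero, with the same types above $q_1$ and $n$. By Proposition 2.1(b), it suffices to prove that $\Pi_1$ is good.

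There is also a good representation $\Pi_0$ over $F_1$ of weight zero and type $\theta_1$. To see this, take a cyclic field $k_1/\mathbb Q$ of degree $n$ in which $q_1$ is inert, and induce a character $z\mapsto\eta(z/\bar z)$ from $F_1k_1$. The automorphic character $\eta$ of the norm-one torus can be prescribed at infinity and on the units above $q_1$, because this compact group embeds in the adelic quotient.

We now choose the field over which $\Pi_0$ and $\Pi_1$ will be compared. Take a second large prime $\ell\not\equiv1\pmod n$, split in $E$. Put
$$F_*=F_1L(\sqrt{-1}),\qquad\mathcal G=\mathrm{Gal}(F_*/F_1^+).$$
Note that $\zeta_m\in F_*$. Let $N_0$ be the extension of $F_*(\zeta_\ell)$ cut out by the projectivizations of $\bar r_\ell(\Pi_0)$ and $\bar r_\ell(\Pi_1)$. Then
$$\mathrm{Gal}(N_0/F_*(\zeta_\ell))\text{ has no quotient of prime order }r<n.\tag{3.1}$$
Indeed, the image for $\Pi_1$ is primitive, hence large, so its projective image is simple up to index dividing $n$. The projective image for $\Pi_0$ is an extension of $\mathbb Z/n$ by a subgroup of the diagonal torus of $PGL_n$. A character of order $r$ would have to factor through the latter image. But the $n$-cycle has no invariants, and hence no coinvariants, on the $r$-part of the diagonal subgroup.

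Choose $\beta_1,\beta_2,\beta_3\in F_*$, congruent to $1$ modulo $q_1$, generating primes above three distinct rational primes that split in $F_*$ and are unramified in $N_0$. Let $N/\mathbb Q$ be a finite Galois extension containing $N_0$, $\zeta_{q_1-1}$, the $\beta_i^{1/m}$, and the fields cut out by $\bar r_\ell(\Pi_0)$ and $\bar r_\ell(\Pi_1)$.

**Lemma 3.2.** *There are a totally real solvable extension $M_0/\mathbb Q$, linearly disjoint from $N$ and split at $q_1$ and $\ell$, and a finite set of primes $S$ not containing $q_1$ or $\ell$, with the following properties. Every other prime that is at most $n^2$ or ramifies in $NM_0$ lies in $S$. The places of $M_0$ above $S$ split completely in $NM_0$.*

*Proof.* First choose a solvable field with the required completions at $q_1$, $\ell$, $\infty$, the small primes, and the primes ramified in $N$. It may ramify at further primes $p$. For each such $p$ and each prime power $r^a\mid[N:\mathbb Q]$, Kummer theory gives $b$ with
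$$p^{1/r^b}\notin N(\mu_{r^\infty},q_1^{1/r^\infty},\ell^{1/r^\infty}).$$
Choose a new prime $p'$ that splits completely in $N(\mu_{2r^{a+b}},q_1^{1/r^{a+b}},\ell^{1/r^{a+b}})$ and modulo which $p$ is not an $r^b$th power. Adjoin the subfield of $\mathbb Q(\zeta_{p'})$ of degree $r^{a+b}$. It is real, it is split at $q_1$ and $\ell$, and its residue degree at $p$ is divisible by $r^a$. Its only ramified prime already splits in $N$. Linear disjointness follows by considering ramification. ∎

From now on, put $M=F_1M_0$, $M_*=M'(\sqrt{-1})$ and $N_1=N_0M_0$. The extension $M/M^+$ is unramified at finite places, and $\mathrm{Gal}(M_*/M^+)=\mathcal G$.

Let $C$ be the compositum of $N_1$ with the maximal abelian extension of $M_*$ of exponent $m$ unramified outside $S\cup\{q_1\}$. The conjugates of the $\beta_i$ give a surjective Kummer map
$$(\kappa_1,\kappa_2,\kappa_3):\mathrm{Gal}(C/N_1)\longrightarrow(\mu_m^{\mathcal G})^3.$$
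Let $\epsilon\in\mu_m^{\mathcal G}$ be $\zeta_m$ at the identity and $1$ elsewhere.

For every $g$ with $\kappa_1(g)=\epsilon$ or $\kappa_2(g)=\epsilon$, choose two places of $N_1$ of degree one with Frobenius $g$. Call the underlying places of $M^+$ $w_2,\dots,w_s$, and their residue characteristics $q_2,\dots,q_s$. By Chebotarev's theorem, we can arrange that each $q_j$ belongs to a triple $(t_j,q_j,\theta_j)$ as above.

Let $u$ be one more place of $M^+$, below a place of degree one whose Frobenius has Kummer image $(1,1,\epsilon)$. We take all these new primes distinct and outside $S\cup\{q_1,t_1,\ell\}$. The place $u$ will be chosen last, of very large norm.

**Lemma 3.3.** *Fix $j\ge2$. Let $\chi$ be a character of $G_{M_*}$ of prime order $r\le n$, unramified outside $S\cup\{q_1,w_j,u\}$. There is a place above some $w_i$, $i\neq j$, at which $\chi$ is nontrivial if $r<n$, and trivial if $r=n$.*

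*Proof.* The conjugates of the $\beta_i$ are local $m$th powers above $S\cup\{q_1\}$, and units elsewhere. The matrix of their power residue symbols at the places above $w_j$ and $u$ contains an invertible triangular submatrix of size $2|\mathcal G|$. So they generate the product of the unit groups at these places modulo $m$th powers. By the reciprocity law, $\chi$ is unramified there, and therefore factors through $\mathrm{Gal}(C/M_*)$.

Every element of the cosets $\kappa_1^{-1}(\epsilon)$ and $\kappa_2^{-1}(\epsilon)$ is a Frobenius above some $w_i$ with $i\ne j$. These cosets generate $\mathrm{Gal}(C/N_1)$. If $r<n$ and $\chi$ is trivial on them, then (3.1) shows that $\chi$ factors through $M_*(\zeta_\ell)$. This is impossible, as $\chi$ is unramified at $\ell$.

Let $r=n$. If $\chi$ is nontrivial on $\ker\kappa_1$, it takes the value $1$ on the first coset. Otherwise it takes the value $1$ where $\kappa_1=1$ and $\kappa_2=\epsilon$. ∎

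Let $R$ consist of the places above $S\cup\{q_1\}$, together with $w_2,\dots,w_s$ and $u$. Put $G=G_R$. Let $U\subset G(\mathbb A^\infty)$ be maximal compact, and hyperspecial outside $R$. Put
$$Y=G(M^+)\backslash G(\mathbb A^\infty)/U.$$

Every torsion element of $G(M^+)$ is central. Otherwise it would generate a cyclotomic extension of $M$ of degree $n$, unramified outside $S$. By Lemma 3.3 this extension splits at some $w_i$, so it cannot embed in the local division algebra.

View $\theta_i$ as a character of $U$ through the residue fields of the division algebras at $w_i$, or at all places above $q_1$ if $i=1$. For nonempty $I\subset\{1,\dots,s\}$, let $\mathcal M_I$ be the space of functions on $G(M^+)\backslash G(\mathbb A^\infty)$ that transform under $U$ by $\prod_{i\in I}\theta_i$. It has an orthonormal basis indexed by $Y$. In this basis the Hecke operators at split places outside $R$ have entries in $\mathcal O=\mathbb Z[\zeta_{t_1\cdots t_s}]$.

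The eigensystems in $\mathcal M_I$ are the RACSDC representations of weight zero that have type $\theta_i$ for $i\in I$, are Steinberg at the other places of $R$, and are unramified elsewhere.

**Lemma 3.4.** *Let $\pi$ occur in $\mathcal M_I$. Suppose that $I$ omits at most one index, or that $1\in I$ and $p\in\{t_2,\dots,t_s\}$. Then $\bar r_p(\pi)(G_{M'(\zeta_{2p})})$ is adequate.*

*Proof.* First let $p\le n$, so that $M'(\zeta_{2p})=M_*$. The image $\Gamma$ contains a $t_i$-group for each $i\in I$ with $i\ge2$. By Lemma 2.5 and Proposition 2.4, we may assume that $\Gamma$ is monomial. Let $\Sigma$ be its permutation image. At the places above these $w_i$, inertia is trivial in $\Sigma$ and Frobenius is an $n$-cycle.

If $\Sigma\ne A_n$, then either $\Sigma$ has order $n$, or it has a character of prime order $r<n$. Both contradict Lemma 3.3, so $\Sigma=A_n$. If $p=n$, we apply Proposition 2.4. If $p<n$, a $t_i$-group has order prime to $p$, so it spans the matrix algebra. The diagonal subgroup of $\Gamma$ also has order prime to $p$, and it acts by $n$ distinct characters. Hence
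$$H^1(\Gamma,\mathfrak{gl}_n)=H^1(A_n,\overline{\mathbb F}_p^{\,n})=H^1(A_{n-1},\overline{\mathbb F}_p)=0,$$
and $\Gamma$ is adequate.

Now let $p>n$. The image of $G_{M'}$ contains a $t_i$-group for some $i\in I$. If it is large, it remains so over $M'(\zeta_p)$. If it is monomial, its order is prime to $p$, and we need only prove irreducibility over $M'(\zeta_p)$. Were this false, the representation would be induced from the kernel of a character $\chi$ of $\mathrm{Gal}(M'(\zeta_p)/M')$ of order $n$.

If $p\in S\cup\{q_1\}$, Lemma 3.3 gives a place of type $\theta_i$ where $\chi$ is trivial. This contradicts local irreducibility. Otherwise $p>n^2$ is unramified in $M'$, and $\pi$ is unramified or Steinberg at some place above $p$. The characters of tame inertia there have base $p$ digits in $[0,n-1]$. Twisting by $\chi$ adds $a(p-1)/n$ to every digit, for some $0<a<n$, without carries. So the representation is not isomorphic to its twist by $\chi$, a contradiction. ∎

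**Lemma 3.5.** *Let $I$ omit at most one index, and let $\pi_1,\pi_2$ occur in $\mathcal M_I$ with $\bar r_p(\pi_1)\cong\bar r_p(\pi_2)$. If $p=q_i$ with $i\in I$, assume that they connect at the places of type $\theta_i$. If $\pi_1$ is good, so is $\pi_2$.*

*Proof.* Let $P$ be the set of Steinberg places above $p$. Suppose first that $P$ is empty. By Lemma 2.3, the two representations connect everywhere over a solvable CM extension of $M'$ (of $M_*$, if $p=2$). We choose this extension linearly disjoint from the field cut out by the residual representation and $\zeta_p$. Lemma 3.4 and Propositions 2.2 and 2.1(a) give the result.

In general we reduce to this case by Hida theory on $G_{R\setminus P}$. Let $\Delta$ be the group of integral diagonal matrices at $P$, with finite quotients $\Delta_b$. Let $\mathcal S_b$ be the $P$-ordinary part of the $p$-adically integral forms of level $\mathrm{Iw}_1(v^b)$ at $v\in P$, with the same conditions as before elsewhere. Let $\mathcal H$ be the abstract spherical Hecke algebra at split places away from $R$ and $p$, with coefficients in the Iwasawa algebra of $\Delta$.

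Call an eigenform *separated* if its character of $\Delta$ has $n$ distinct components at each $v\in P$. Such a form is a principal series at $P$, so its Galois representation is potentially crystalline and ordinary there [G]. Let $f$ be an ordinary eigenform of Iwahori level belonging to $\pi_2$.

We claim that an element of $\mathcal H$ that kills all separated eigenforms congruent to $f$ also kills $f$. Stabilizers have bounded order, so there is an integer $c\ne0$ such that, for every $b$,
$$cf=\sum_{\delta\in\Delta_b}\delta f_b$$
with $f_b$ in the localization of $\mathcal S_b$ at the residual representation. Choose surjections $\lambda_v:\mathcal O_v^\times\to\mathbb Z_p$, and put $\lambda(\delta)=\sum_{v,i}i\lambda_v(\delta_{v,i})$. Fix $p^a>n$. For $h>a$, the function
$$\varphi=1-p^{h-a}\mathbf 1_{\{0,\dots,p^a-1\}}$$
on $\mathbb Z/p^h$ involves only characters of order greater than $p^a$. For large $b$, therefore, $\sum_\delta\varphi(\lambda(\delta))\delta f_b$ is a combination of separated eigenforms. It is congruent to $cf$ modulo $p^{h-a}$. Letting $h\to\infty$ proves the claim. In particular, such eigenforms exist.

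Define $\Delta'$, $\mathcal S'_b$ and $\mathcal H'$ in the same way over $M'$, using only Hecke operators at places that split completely over $M^+$. The norm gives a homomorphism $\mathcal H'\to\mathcal H$. Applying the claim to the base change of $\pi_1$, we obtain a separated eigenform over $M'$ with our residual representation. By the first paragraph, now using Lemma 2.3(iii), every separated eigenform congruent to $f$ is good. Its base change lies in some $\mathcal S'_b$. By the claim, the character of $\mathcal H'$ defined by $f$ vanishes on the common annihilator of the $\mathcal S'_b$.

The ordinary part is unchanged when the $\mathrm{Iw}_0$-level is deepened. (This is the double coset identity of [G, §2.5], which holds for every $p$.) Consequently, the Pontryagin dual of the ordinary forms of all levels with divisible torsion coefficients is finitely generated over the Iwasawa algebra. Its $\Delta'$-coinvariants are dual to the ordinary forms of Iwahori level. Our character lies in the support of this module and is trivial on $\Delta'$, so it lies in the support of the coinvariants. It is thus the eigensystem of a classical form over $M'$, whose Galois representation is $r_p(\pi_2)|G_{M'}$. ∎

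Write $\mathcal M$ for the space with all indices, and $\mathcal M^{(j)}$ for the space omitting only $j$. Let $e_j$ be the orthogonal projector onto the good part of $\mathcal M^{(j)}$.

**Lemma 3.6.** *The number $\delta=\operatorname{tr}e_j/|Y|$ is positive and independent of $j$. If $\delta=1$, then $\Pi_1$ is good.*

*Proof.* Modulo a prime above $t_j$, the Hecke modules $\mathcal M_I$ and $\mathcal M_{I\cup\{j\}}$ coincide. Their localizations at each residual representation therefore have equal dimensions.

In the situations of Lemma 3.4, goodness depends only on this residual representation, by Proposition 2.1(b). Indeed, the forms are Steinberg above $t_j$ if $t_j\in S$, and Fontaine–Laffaille otherwise. So $\delta$ is the proportion of good forms in $\mathcal M$.

At every place of $R$ not above $q_1$, the representations $\bar r_\ell(\Pi_0)$ and $\bar r_\ell(\Pi_1)$ are unramified and scalar, and the norm is $1$ modulo $\ell$. So Steinberg lifts exist there. By Proposition 2.1, the space $\mathcal M_{\{1\}}$ contains a good form, and a form that is good if and only if $\Pi_1$ is. Successive congruences modulo $t_2,\dots,t_s$ carry both into $\mathcal M$. ∎

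**Lemma 3.7.** *There is an integer $D_j$, independent of $u$ and divisible only by the primes $q_i$ with $i\ne j$, such that $D_je_j$ has entries in $\mathcal O$.*

*Proof.* Let $\mathbb T$ be the Hecke algebra of $\mathcal M^{(j)}$ over $\mathcal O$. Goodness is Galois invariant, so $e_j\in\mathbb T\otimes\mathbb Q$. If $p$ is not one of these $q_i$, Lemma 3.5 shows that $e_j$ is $0$ or $1$ on each completion $\mathbb T_{\mathfrak m}$ above $p$.

Let $p=q_i$. The residual representation is irreducible, so there is a Galois representation over $\mathbb T_{\mathfrak m}$. Its restrictions to the places of type $\theta_i$ give a map $\mathcal R\to\mathbb T_{\mathfrak m}$, with $\mathcal R$ as in Lemma 2.6. Two points on one component of $\mathcal R[1/p]$ lie on one geometric component once one of them is replaced by a Galois conjugate. By Lemma 3.5, $e_j$ is therefore the image of an idempotent of $\mathcal R[1/p]$. Lemma 2.6 applies. ∎

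Every Galois conjugate of $e_j$ is again an orthogonal projector, since Hecke operators are normal. Its rows have norm at most $1$. A nonzero entry has a conjugate of absolute value at least $1/D_j$. Hence each row of $e_j$ or $1-e_j$ has at most $C_1$ nonzero entries, where $C_1$ is independent of $u$. The diagonal entries belong to the finite set
$$\Xi_j=\{a\in D_j^{-1}\mathcal O:\text{ all conjugates of }a\text{ lie in }[0,1]\}.$$

**Lemma 3.8.** *Let $\varepsilon>0$, and let $u$ have sufficiently large norm. If $e$ is $e_j$ or $1-e_j$, and $e\ne0$, then $\operatorname{tr}e/|Y|$ is within $\varepsilon$ of a nonzero element of $\Xi_j$.*

*Proof.* Before choosing $u$, take a split place $v\notin R$ of large norm. Let $T$ be the Hecke operator of $\mathrm{diag}(\varpi,1,\dots,1)$ at $v$, of degree $h$. Then $TT^*=h+Z$, where $Z$ is the operator of $\mathrm{diag}(\varpi,1,\dots,1,\varpi^{-1})$.

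We first show that at most $C_2$ of the cosets defining $Z$ lead from a given point of $Y$ to another given point, where $C_2$ depends only on $M$ and $n$. Two such cosets differ by an element $\gamma\in G(M^+)$ that lies in a fixed conjugate of $U$ away from $v$, and has elementary divisors between $\varpi^{-2}$ and $\varpi^2$ at $v$.

These elements commute if $u$ is large. Otherwise two of them would generate the division algebra, and $n^2$ words of bounded length would form a basis. The discriminant of that basis would be a nonzero element of $M$, divisible by $u$, of height bounded in terms of $v$. So the elements $\gamma$ lie in a field of degree at most $n$ over $M$. They have absolute value $1$ at infinity, are units away from $v$, and have bounded valuations at $v$. Kronecker's theorem bounds their number.

Put $d(x)=e(x,x)$, and let $\bar d$ be its mean. We also regard $d$ as a diagonal operator. Let $\mathcal A$ be the averaging operator $T/h$ on scalar functions on $Y$. Then
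$$TdT^*=h\,\mathcal Ad+Z_d,$$
where $Z_d$ is given by the cosets of $Z$ with weights in $[0,1]$. As $e$ commutes with $T$, we have $\operatorname{tr}(eTdT^*)=\operatorname{tr}(deTT^*)$. A row of $e$ vanishes when its diagonal entry does. Hence
$$h\,|\langle d,d-\mathcal Ad\rangle|\le|\operatorname{tr}(eZ_d)|+|\operatorname{tr}(deZ)|\le2C_1C_2\,|\operatorname{supp}d|.$$

The function $d$ is orthogonal to every nontrivial automorphic character $\chi$. Indeed, a cuspidal representation with a Steinberg component has no nontrivial self-twist [AC], so $\operatorname{tr}(e\chi)=0$.

On the orthogonal complement of the characters, strong approximation shows that the components at $v$ are infinite-dimensional. The classification of spherical unitary representations [Ta] then gives $\|\mathcal A\|\le n(Nv)^{-1/2}\le1/2$ there. It follows that
$$\sum_{x\in Y}(d(x)-\bar d)^2\le\frac{4C_1C_2}{h}\,|\operatorname{supp}d|.$$
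If $h>4C_1C_2/\varepsilon^2$, some $x\in\operatorname{supp}d$ satisfies $|d(x)-\bar d|<\varepsilon$. ∎

*Proof of Theorem 3.1.* Take $\varepsilon$ smaller than half the least distance between distinct elements of $\bigcup_j\Xi_j$. By Lemmas 3.6 and 3.8, $\delta$ is within $\varepsilon$ of a nonzero $a\in\bigcap_j\Xi_j$. No prime divides all the $D_j$, so $a$ is an algebraic integer. Its conjugates lie in $(0,1]$, so $a=1$ and $\delta>1/2$.

If $\delta\ne1$, the same argument applied to $1-e_j$ gives $1-\delta>1/2$, which is absurd. Thus $\delta=1$, and $\Pi_1$ is good. ∎

## 4. A converse theorem

The notation of §3 is now released. Let $F/k$ be a CM quadratic extension, $N\ge2$, and $n=2N-1$. Let $T$ be a nonempty finite set of finite places of $k$ that split in $F$. For $v\in T$, fix a place $\tilde v\mid v$ and a supercuspidal representation $\sigma_v$ of $GL_n(F_{\tilde v})$.

Let $X=\bigotimes X_v$ be an irreducible admissible representation of $GL_N(\mathbb A_F)$ with tempered components and automorphic central character.

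**Theorem 4.1.** *Suppose that, for every RACSDC representation $\Pi$ of $GL_n(\mathbb A_F)$ with $\Pi_{\tilde v}$ an unramified twist of $\sigma_v$ for all $v\in T$, the complete function $L(s,\Pi\times X)$ is entire and bounded in vertical strips, and satisfies*
$$L(s,\Pi\times X)=\epsilon(s,\Pi\times X)L(1-s,\widetilde\Pi\times\widetilde X).$$
*Then $X$ agrees at almost all places with an isobaric sum of unitary cuspidal representations.*

Let $P_N\subset GL_N$ be the mirabolic subgroup, fixing a covector $e_0$. For $\xi\in X$ with Whittaker function $W_\xi$, put
$$U(\xi)=\sum_{\gamma\in N_N(F)\backslash P_N(F)}W_\xi(\gamma),$$
where $N_N$ is the upper unipotent subgroup. The usual gauge estimates [CPS, §6] give absolute convergence and the bound $U(g\xi)\ll\|g\|^A$. At a fixed level, the implied constant is a continuous seminorm in $\xi$. Here and below, $A$ denotes a sufficiently large constant depending only on $X$.

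For a nonzero rational covector $e=e_0\circ\gamma$, put $U_e(\xi)=U(\gamma\xi)$. We shall prove that, for suitable $\xi$, this depends continuously on $e$.

Let $V=\Lambda_0\oplus\Lambda_1$ be a Hermitian space over $F$, with $\Lambda_0,\Lambda_1$ isotropic of dimension $N$. Let $H$ be its similitude group, with multiplier $\nu$, and let $P$ be the stabilizer of $\Lambda_0$. For $p\in P$ and $w\in V$, put
$$a(p)=\nu(p)^{-1}p|_{\Lambda_0}\in GL_N,\qquad e_w=\langle\cdot,w\rangle|_{\Lambda_0}.$$
Then $e_{pw}=e_w\circ a(p)^{-1}$. Fix an anisotropic vector $w_0$ with $e_{w_0}=e_0$. Its stabilizer $G$ is the quasi-split unitary group in $n$ variables. By Witt's theorem, $H(k)$ is transitive on anisotropic vectors. So is $P(k)$, by direct computation. Consequently, $G(k)$ is transitive on maximal isotropic subspaces.

Let $I(s)$ be the representation of $H(\mathbb A)$ obtained by normalized induction from $X|\det|^{s-1/2}$, composed with $a$. Let $\hat I(s)$ be the target of the standard intertwining operator. It is induced from the conjugate dual of $X$, twisted by $|\det|^{1/2-s}$ and by an idele class character of $\nu$. For a Whittaker function $W$ of a generic representation $\tau_v$ of $G(k_v)$, put
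$$\Psi_v(W,f_s)=\int_{N_G(k_v)\backslash G(k_v)}W(g)\,W_{f_s(g)}(1)\,dg.$$

**Proposition 4.2** ([MS; CW, Theorems 1.1, 1.2 and §2]). *At a finite place, $\Psi_v$ is rational in $Nv^{-s}$ and is not identically zero. There is a rational multiple $A_v:I_v(s)\to\hat I_v(s)$ of the standard intertwining operator such that*
$$\Psi_v(W,A_vf_s)=c_v(s)\,\gamma(s,\Pi_v\times X_v)\,\Psi_v(W,f_s),$$
*where $\Pi_v$ is the base change of $\tau_v$. For unramified data, normalize the spherical section by the factor $L(2s,X_v,\mathrm{Asai})$. Its integral is then $L(s,\Pi_v\times X_v)$, and $A_v$ takes it to the similarly normalized dual section.*

The factor $c_v(s)$ is a product of Langlands constants and of values of central characters and of $|\cdot|^s$ at fixed global elements. For automorphic $\tau$, the product formula gives $\prod_{v<\infty}c_v(s)=c_\infty(s)^{-1}$, an exponential function depending on $\tau$ only through $\tau_\infty$.

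We also need to know that $\Psi_v$ converges for $\operatorname{Re}s>0$ when $\tau_v$ is tempered. The diagonal torus of $G$ lies in the Levi subgroup $GL_1^{N-1}\times U(1,1)$. Let $a_1,\dots,a_N$ be the Iwasawa coordinates in $GL_N$ of one of its elements. The ratio of the modulus characters of the two Borel subgroups is $\prod|a_i|$. The tempered estimates for Whittaker functions therefore bound the integrand by $\prod|a_i|^{\operatorname{Re}s}$, up to logarithms.

At a nonsplit place, $|a_N|=1$. At a split place, $|a_N|\asymp\min(|z|,|z|^{-1})$, where $z$ is the middle coordinate. The simple roots are bounded on the support of $W$, so the integral is dominated by convergent geometric series.

We now choose sections $f_s\in I(s)$ and $\hat f_s\in\hat I(s)$. Let $S$ consist of all places above a finite set of places of $\mathbb Q$. We require it to contain $T$, the archimedean places, the places where any datum is ramified, and two more finite places $v_1,v_2$. Outside $S$, take the normalized spherical sections.

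At finite $v\in S$, take $\hat f_{v,s}=A_vf_{v,s}$, clearing denominators so that both are Laurent polynomials. We require that $W_{f_{v,s}(1)}(1)\not\equiv0$, together with the following conditions.

(i) For $v\in T$, the section is fixed by a compactly supported idempotent on $G(k_v)$ belonging to the supercuspidal component dual to that of $\sigma_v$.

(ii) At $v_1$, the section $\hat f$ is supported where $h^{-1}\Lambda_0$ is transverse to $\Lambda_0$.

(iii) At $v_2$, the section $f$ is constant on a small compact open subgroup of the opposite unipotent radical, and vanishes off its $P$-translates.

In (i), the nonvanishing of $\Psi_v$ gives the required value at $1$, after translating by $G(k_v)$ and conjugating the idempotent. In (ii), choose $\hat f$ with compact support in the big cell and apply the inverse operator. Its value at $1$ is a nonzero rational multiple of the integral over that cell.

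Fix a large integer $B$. Choose a generic discrete series $\tau_\infty$ of $G(k_\infty)$ and a unit vector $x_\infty$, finite under a maximal compact subgroup, with Whittaker function $W_\infty$. Put
$$\omega(g)=\deg(\tau_\infty)\langle gx_\infty,x_\infty\rangle.$$
By taking the parameter of $\tau_\infty$ far from the walls, we make $\omega$ decay faster than any prescribed power of $\|g\|$ [TV]. This power is chosen after $B$.

The Kirillov model of $X_\infty$ contains all smooth functions compactly supported modulo $N_N$ [J]. Also $H(k_\infty)=P(k_\infty)G(k_\infty)$. We can thus choose entire sections $f^0_s,\hat f^0_s$ whose Whittaker functions on $G(k_\infty)$ have fixed compact support modulo $N_G$, and whose integrals $\alpha(s),\hat\alpha(s)$ against $W_\infty$ are not identically zero. These integrals are entire and bounded in strips. Put
$$f_{\infty,s}=e^{s^2}y^s\,\hat\alpha(s)L_\infty(s)f^0_s,\qquad\hat f_{\infty,s}=e^{s^2}y^s\,\alpha(s)c_\infty(s)\epsilon_\infty(s)\widetilde L_\infty(1-s)\hat f^0_s.$$
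Here the archimedean factors are those of $\Pi_\infty\times X_\infty$, and $y>0$ will be chosen below.

Let $f$ be the integral of $f_s$ over $\operatorname{Re}s=\sigma$, and $\hat f$ the integral of $\hat f_s$ over $\operatorname{Re}s=1-\sigma$. These do not depend on $\sigma>1$. Finally, put
$$f^\sharp(h)=\int_{G(k_\infty)}\omega(g)f(hg)\,dg,$$
and define $\hat f^\sharp$ in the same way.

Convolution with $\omega$ preserves $\alpha(s)$. After a translation by $G(k_\infty)$ and a suitable choice of $y$, we may therefore assume that $\xi=f^\sharp(1)$ satisfies $W_\xi(1)\ne0$. The vector $\xi$ is spherical outside $S$. At infinity it lies in a Sobolev completion of high order, on which $U$ is continuous.

For a rational maximal isotropic subspace $\Lambda=\delta^{-1}\Lambda_0$ and a rational anisotropic vector $w$, put
$$f_\Lambda(w,h)=U_{e_{\delta w}}(f(\delta h)),\qquad E_w(f,h)=\sum_\Lambda f_\Lambda(w,h).$$
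The term $f_\Lambda$ is independent of the choice of $\delta\in H(k)$. Its essential property is that *it depends on $w$ only modulo $\Lambda$*.

Let $\|\Lambda\|$ be the Plücker height of $\Lambda$ over $\mathbb Q$, and $\|w\|$ the height of $w$. Choose rational representatives of polynomial height. In the Iwasawa decomposition $\delta h=p\kappa$, the matrix $a(p)$ has polynomial norm, and $|\det a(p)|\ll\|h\|^A/\|\Lambda\|$. Moving $\sigma$ to the right gives
$$f_\Lambda(w,h),\ \hat f_\Lambda(w,h)\ll\|\Lambda\|^{-B}\|h\|^{AB}\|w\|^A.\tag{4.1}$$
The same bound holds for derivatives in $h$ of order at most $B$. By the choice of $\omega$, it also holds for $f^\sharp$ and $\hat f^\sharp$.

**Lemma 4.3.** *If $h_vw_0=w$ for all $v\in T\cup\infty$, then $E_w(f^\sharp,h)=E_w(\hat f^\sharp,h)$.*

*Proof.* We have $E_{\gamma w}(f,\gamma h)=E_w(f,h)$ for rational $\gamma$. It therefore suffices to show that
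$$\mathcal D(g)=E_{w_0}(f^\sharp,gh)-E_{w_0}(\hat f^\sharp,gh)$$
vanishes on $G(k)\backslash G(\mathbb A)$ when $h$ is trivial at $T\cup\infty$. This function has moderate growth, and it is cuspidal by (i). So it is enough to show that it is orthogonal to cusp forms.

Transfer the idempotents and $\omega$ to the cusp form. We may then assume that it is factorizable, has archimedean component $x_\infty$, and generates a representation $\tau$ whose components at $T$ are unramified twists of the $\sigma_v$. The two pairings unfold to the contour integrals of $\prod_v\Psi_v$ for $f_s$ and $\hat f_s$, translated by $h$. Both vanish unless $\tau$ is generic.

For generic $\tau$, the base change $\Pi$ [Mo] is cuspidal because of $T$, and regular algebraic because of $\tau_\infty$. So it is tempered, and the hypothesis of the theorem applies. At a finite place, $\Psi_v/L(s,\Pi_v\times X_v)$ is holomorphic for $\operatorname{Re}s>0$. By the local functional equation it is also holomorphic for $\operatorname{Re}s<1$. It is therefore a Laurent polynomial.

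The first integrand is thus $e^{s^2}y^s\alpha(s)\hat\alpha(s)L(s,\Pi\times X)$ times finitely many Laurent polynomials. By the local and global functional equations, the second integrand is the same entire function. We may shift one contour to the other. ∎

We shall apply this identity with the support in (iii) shrunk by a large factor $\varrho$, keeping the value at $1$ fixed. This amounts to translating both sections by a central element of $GL_N$ at $v_2$ and multiplying by an exponential in $s$. The bound (4.1) for $f^\sharp$ is uniform in $\varrho$. The bound for $\hat f^\sharp$ acquires a factor $\varrho^{AB}$. Both sections remain fixed by one open subgroup of $P(k_{v_2})$.

Identify $\Lambda_1$ with the space of covectors, and write vectors of $V$ as $(z,e)$. On a neighbourhood of $w_0$ in $V_S$, choose an analytic map $x\mapsto p(x)\in P(k_S)$ with $p(x)w_0=x$ and $p(w_0)=1$. The kernel of $a$ is transitive on the anisotropic vectors with given $e$. We can therefore arrange that $a(p(z,e))=a_e$ depends only on $e$ and has determinant $1$.

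Let $b\in GL_N(\mathbb A_F)$ have $b_S$ in a small compact neighbourhood of $1$ in $P_N(F_S)$. Lift it to $\tilde b\in P(\mathbb A)$ with $\tilde b_S\in G(k_S)$, and multiply both sections by $|\det b|^{1/2-s}$. We take the neighbourhoods so small that $p(x)\tilde b$ fixes the sections at the finite places of $S$. Implied constants may now depend polynomially on $\|b\|$.

Apply Lemma 4.3 at $h=p(w)\tilde b$. By (iii), any $\Lambda\ne\Lambda_0$ that contributes on the left has $\|\Lambda\|\gg\varrho^{1/A}$. By (ii), only transverse subspaces contribute on the right. For rational $w=(z,e)$ near $w_0$, we obtain
$$c(w)\,U_e(a_eb\xi)=\sum_{\Lambda\cap\Lambda_0=0}\hat f^\sharp_\Lambda(w,p(w)\tilde b)+O\bigl(\varrho^{1-B/A}\|w\|^A\bigr),\tag{4.2}$$
where $c(w)=\delta_P^{1/2}(p(w)\tilde b)$ is smooth and positive.

**Lemma 4.4.** *If $B$ is sufficiently large, the function $U_e(a_eb\xi)$, defined for rational $e$, extends to a continuous function of $b$ and of $e$ near $e_0$ in $\Lambda_{1,S}$. The extension is bounded by a power of $\|b\|$.*

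*Proof.* Let $\mathcal L_i\subset\Lambda_i$ be the coordinate lattices over the $S$-integers of $\mathbb Q$. Let $D=\dim_{\mathbb Q}\Lambda_1$, and let $s_0$ be the number of places of $\mathbb Q$ below $S$. On $S$-adic spaces we use the maximum of the local norms.

Take a nonnegative smooth cutoff $\varphi_0(z)\varphi_1(e)$ near $w_0$, locally constant at the finite places, with $\varphi_1=1$ near $e_0$. Put $u(e)=\varphi_1(e)U_e(a_eb\xi)$. For a large integer $Q$ prime to $S$, and a character $\mu$ of $\Lambda_{1,S}$, put
$$\hat u_Q(\mu)=Q^{-D}\sum_{e\in\mathcal L_1/Q}u(e)\overline{\mu(e)}.$$
This is periodic under $Q\mathcal L_1^\perp$. Put $R=Q^{1/(10Ds_0)}$, and call a quantity *negligible* if it is $O(Q^{-D-2})$. We claim that
$$\hat u_Q(\mu)\text{ is negligible unless }\mu\text{ is within }R^2\text{ of }Q\mathcal L_1^\perp.\tag{4.3}$$

Let $M\le R^2$ be a positive integer prime to $S$, and take $\varrho\asymp R^{1/(2A)}$. Multiply (4.2) by $\varphi_0(z)\varphi_1(e)\overline{\mu(e)}/c(w)$, and average over the grid
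$$z\in\mathcal L_0/(MQ),\qquad e\in\mathcal L_1/Q.$$
The left side becomes $\hat u_Q(\mu)$ times a Riemann sum bounded away from zero. For large $B$, the error term and the terms with $\|\Lambda\|>R$ are negligible.

Each remaining $\Lambda$ is the graph of a map $J:\Lambda_1\to\Lambda_0$ of norm $O(R)$. There is an integer $q\le R$, prime to $S$, with $qJ\mathcal L_1\subset\mathcal L_0$. Put $q'=q/(q,M)$. The grid is stable under the translations $(Je,e)$ with $e\in q'\mathcal L_1/Q$, and these do not change $w$ modulo $\Lambda$.

Along these translations, the summand is $\bar\mu$ times a smooth function. Its derivatives of order at most $B$ are $O(R^{3B/2}Q^{O(1)})$, and it is constant on balls of radius $\gg1/R$ at the finite places. By Poisson summation, the contribution of $\Lambda$ is $O(R^{-B/2}Q^{O(1)})$ unless $\mu$ is within $R^2$ of $(Q/q')\mathcal L_1^\perp$. The exponents denoted $O(1)$ are independent of $B$.

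Suppose now that $\hat u_Q(\mu)$ is not negligible. Taking $M=1$, we find that $\mu$ is within $R^2$ of $Q\beta$, where $\beta\in\mathcal L_1^\perp/q$ and $q\le R$. Suppose that a prime $l$ divides the order of $\beta$ modulo $\mathcal L_1^\perp$. Take for $M$ the least power of $l$ exceeding $R$. Then $\mu$ is also within $R^2$ of $Q\beta'$, where $\beta'$ has denominator at most $R$ and prime to $l$. Thus $\beta\neq\beta'$. By the product formula,
$$|Q(\beta-\beta')|\gg(Q/R^2)^{1/s_0},$$
which is impossible for large $Q$. This proves (4.3).

Let $u_Q$ be the inverse Fourier transform of $\hat u_Q$ restricted to $|\mu|\le R^2$. It is continuous in $e$ and $b$. The quotient by $Q\mathcal L_1^\perp$ has volume $O(Q^D)$, so (4.3) gives $u_Q=u+O(Q^{-1})$ on $\mathcal L_1/Q$.

If $Q\mid Q'$ and $Q'\le Q^3$, then
$$\hat u_Q(\mu)=\sum_{\lambda\in Q\mathcal L_1^\perp/Q'\mathcal L_1^\perp}\hat u_{Q'}(\mu+\lambda).$$
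On the ball defining $u_{Q'}$, every term with $\lambda\ne0$ is $O(Q'^{-D-2})$, by (4.3). On the part of that ball where $|\mu|>R^2$, the function $\hat u_Q$ is negligible. The ball has volume $O(Q'^{1/5})$. Hence $u_Q-u_{Q'}=O(Q^{-1})$ uniformly.

Any two integers $Q_1\le Q_2\le Q_1^2$ can be compared through $Q_1Q_2$. By repeated squaring, the functions $u_Q$ converge uniformly as $Q\to\infty$. The limit equals $u$ at every rational point, as we see by taking $Q$ divisible by its denominator. All the estimates were polynomial in $\|b\|$. ∎

*Proof of Theorem 4.1.* Consider the dense set of $g\in GL_N(\mathbb A_F)$ for which $e=e_0\circ g_S^{-1}$ is rational. On this set, put $\Phi(g)=U_e(g\xi)$. Both the set and the function are left invariant under $GL_N(F)$.

By Lemma 4.4, $\Phi$ extends continuously to $\Omega\times GL_N(\mathbb A_F^S)$ for a neighbourhood $\Omega$ of $1$. By weak approximation, every $g$ can be moved into this open set by a rational matrix of height polynomial in $\|g\|$. So $\Phi$ extends to a continuous function of moderate growth on $GL_N(F)\backslash GL_N(\mathbb A_F)$.

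It is a Hecke eigenfunction outside $S$, with the eigenvalues of $X$. It is nonzero, since its Whittaker coefficient at $1$ is $W_\xi(1)$. After convolution at $S$, we may assume that it is smooth and of uniform moderate growth.

It remains to extract an automorphic representation. Take a minimal standard parabolic subgroup along which $\Phi$ has a nonzero constant term, and let $\mathsf M$ be its Levi component. After a translation at $S$, this constant term is a nonzero cuspidal function on $\mathsf M(\mathbb A_F)$. Pairing with a suitable cuspidal Hecke eigenform on $\mathsf M(\mathbb A_F)^1$ gives a nonzero continuous function $\psi$ on the real split centre $\mathbb R^r$.

The spherical Hecke algebras of $\mathsf M$ act on such functions by finite combinations of translations, and they are finite over those of $GL_N$. Central elements at two places of different residue characteristics give a dense group of translations. So the translates of $\psi$ span a finite-dimensional space, which must contain an exponential.

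It follows that $X$ has the Hecke eigenvalues of a representation induced from a cuspidal representation of $\mathsf M$. Its factors are unitary because $X$ is tempered. ∎

## 5. The Langlands reciprocity conjecture

We can now prove the main theorem.

**Theorem 5.1.** *Let $k$ be totally real, and let $K/k$ be a finite Galois extension with $K$ totally real or CM. For every irreducible representation $\rho$ of $\mathrm{Gal}(K/k)$ of dimension $d$, there is a cuspidal automorphic representation $\pi$ of $GL_d(\mathbb A_k)$ with $L_v(s,\rho)=L_v(s,\pi)$ at every finite place $v$.*

*Proof.* Complex conjugation $c$ is central in $\mathrm{Gal}(K/k)$. Apply Brauer's theorem, and keep the part on which $c$ acts as it does in $\rho$. This gives
$$\rho=\sum_in_i\,\mathrm{Ind}_{L_i}^k\chi_i,\qquad n_i\in\mathbb Z,$$
where $L_i\subset K^+$, the group $\mathrm{Gal}(K/L_i)$ is solvable, and $\chi_i$ is a character.

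Choose a prime $n=2N-1$ as in §3, with $N\ge[K:k]$. Put $L=K^+\mathbb Q(\zeta_{n!})^+$. Let $E$ be as in §3, with its two specified ramified primes also unramified in $K$, and put $F=kE$.

Let $T$ consist of the places above $q_1$ and one place above $n$. At the former, take $\sigma_v$ of type $\theta_1$. At the latter, take a simple supercuspidal representation, whose parameter is primitive [BH].

Let $X_i$ be the representation of $GL_N(\mathbb A_F)$ attached, place by place, to the sum of $\mathrm{Ind}_{FL_i}^F\chi_i$ and $N-[L_i:k]$ trivial characters. Let $\Pi$ be as in Theorem 4.1. By Theorem 3.1, it has a base change to $FL$. Since $L/L_i$ is solvable, Proposition 2.1(a) gives a cuspidal base change $\Pi_i$ to $FL_i$. Local-global compatibility yields
$$L(s,\Pi\times X_i)=L(s,\Pi_i\otimes\chi_i)\,L(s,\Pi)^{N-[L_i:k]},$$
and the same identity for the global $\epsilon$-factors. The right side is a product of standard $L$-functions of cusp forms of degree $n>1$. Theorem 4.1 therefore applies to $X_i$.

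Hence there are distinct unitary cuspidal representations $\pi_j$ over $F$, and integers $m_j$, such that the Frobenius eigenvalues of $\rho|G_F$ are those of $\sum_jm_j\pi_j$ at almost all places. The Satake parameters of the $\pi_j$ at these places are roots of unity.

We finish as in [Mu]. By Rankin–Selberg theory [JS],
$$\sum_v\frac{|\operatorname{tr}\rho(\mathrm{Frob}_v)|^2}{Nv^s}\sim\Bigl(\sum_jm_j^2\Bigr)\log\frac1{s-1}\qquad(s\to1^+).$$
Since $\rho|G_F$ is irreducible, Chebotarev's theorem gives $\sum m_j^2=1$. Comparing degrees, the nonzero $m_j$ equals $1$. So $\rho|G_F$ agrees almost everywhere with a cuspidal representation.

Agreement almost everywhere implies equality of the $L$-factors at every finite place $v$, by the argument of [DS, §4]. Twist by a character trivial at $v$ and highly ramified at the other exceptional finite places, and compare functional equations. The poles of the two factors at $v$ lie in $\operatorname{Re}s<1/2$ and are vertically periodic. They cannot be cancelled by the dual factors or by the archimedean ones, so they coincide.

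It remains to descend to $k$. The representation just found is Galois invariant, so it descends to a cuspidal $\pi_E$ over $k$ [AC]. This agrees with $\rho$ at every place that splits in $kE$ and where $\rho$ is unramified.

Fix one choice $E_0$, with quadratic character $\eta$, and put $\pi=\pi_{E_0}$. Let $E$ be another choice, ramified at new primes. Then $\pi$ and $\pi_E$ have the same cuspidal base change to $kEE_0$. Hence $\pi_E$ is $\pi$ or $\pi\otimes\eta$, up to twisting by the character of $kE/k$.

Suppose that each of $\pi$ and $\pi\otimes\eta$ disagreed with $\rho$ at some place where all the data are unramified. Choosing $E$ split at these two places would give a contradiction. So one of them agrees with $\rho$ almost everywhere, and therefore at every finite place. ∎

**Corollary 5.2.** *Every continuous irreducible representation $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to GL_2(\mathbb C)$ is automorphic.*

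*Proof.* The odd case is [KW]. In the even case, complex conjugation acts by $\pm1$, so the field cut out is totally real or CM. ∎

**Corollary 5.3.** *Let $L$ be a totally real or CM field. Then $\zeta_L(s)$ is a product of cuspidal automorphic $L$-functions over $\mathbb Q$, and $\zeta_L(s)/\zeta(s)$ is entire.*

*Proof.* The normal closure of $L$ is totally real or CM. Apply Theorem 5.1 to the constituents of $\mathrm{Ind}_L^{\mathbb Q}1$, exactly one of which is trivial. ∎

## 6. Concluding remarks

The restriction on $K$ enters only through Theorem 3.1, whose proof uses definite unitary groups over the larger field. Theorem 4.1 makes no such assumption. For an arbitrary Artin representation over a CM field, it reduces reciprocity to the analytic properties of twists by cohomological representations. We do not know how to establish those properties when complex conjugation is not central.

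Two of the quoted inputs rest on large bodies of work. The results of [Mo] and [CW] belong to the endoscopic classification for unitary groups, and share its dependence on the stabilization of the twisted trace formula. The results of [Gu] and [GHT] use the classification of finite simple groups.
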